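# Pólya's conjecture for the Dirichlet Laplacian in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $n_0$ such that Pólya's inequality holds for every Dirichlet eigenvalue of every open set of finite measure in $\mathbb R^n$, $n\ge n_0$. It holds with a negative correction of the order of the second Weyl term.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open with $0<|\Omega|<\infty$, and let $\lambda_1\le\lambda_2\le\cdots$ be its Dirichlet eigenvalues. Put $N_\Omega(\lambda)=\#\{k:\lambda_k<\lambda\}$ and $L_n=(2\pi)^{-n}|B_1^n|$, where $B_r^n$ is the ball of radius $r$. Pólya's conjecture (1954) asserts that
$$\lambda_k\ge c_n\Big(\frac{k}{L_n|\Omega|}\Big)^{2/n}\qquad(k\ge1)\tag{1}$$
holds with $c_n=1$.

**Previous results.** The conjecture is known for tiling domains [P], certain products [L, HW], and balls and planar annuli [FLPS]. Tang and Wang [TW] recently proved it for bounded simply connected planar domains.

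For arbitrary open sets, Berezin [B] and Li and Yau [LY] give $c_n=n/(n+2)$. Wang and Xie [WX] obtained a larger constant, still below $1$, in every dimension, and Speciel [S] obtained $c_2=2/3$. Jiang and Lin [JL] obtain any $c_n<1$ on Lipschitz domains above an explicit domain-dependent threshold. To my knowledge, the conjecture was not known in any dimension $n\ge2$, and for $n\ge3$ it was open even for convex sets.

**The new result.** Let $\mathcal P_\Omega(t)=\int_{\mathbb R^n\setminus\Omega}e^{t\Delta}1_\Omega\,dx>0$.

**Theorem.** *There are absolute constants $n_0$ and $c>0$ such that, for all $n\ge n_0$, all open $\Omega\subset\mathbb R^n$ with $0<|\Omega|<\infty$, and all $\lambda>0$,*
$$N_\Omega(\lambda)\le L_n\lambda^{n/2}\big(|\Omega|-c\,\mathcal P_\Omega(n/\lambda)\big).$$
*In particular, letting $\lambda\downarrow\lambda_k$, inequality (1) holds strictly with $c_n=1$.*

For smooth bounded $\Omega$ and large $\lambda$, the correction has order $L_{n-1}|\partial\Omega|\lambda^{(n-1)/2}$. The $n_0$ given by the proof is very large, and I have not computed it. The theorem says nothing about $n<n_0$ or the Neumann problem.

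**Method.** Ilyin [I] combines Bessel's inequality and the bathtub principle with a constraint in Fourier space: a divergence-free field occupies only $n-1$ of the $n$ components. We use the complementary fact. A gradient occupies one component, so a typical direction carries only the fraction $1/n$ of its energy. As a result, treating a fixed number of typical directions semiclassically costs much less than the deficit in the Bessel–bathtub argument.

Two further tools are needed. The first is a Weyl bound for operator-valued potentials whose error is linear in their variation, with no logarithm (§§2–3). The second handles very fine holes, which vary rapidly in every direction. We fill them in (§5), and pay for the added volume with a form that vanishes on $H_0^1(\Omega)$ (§§6–7).

The use of operator-valued potentials goes back to Laptev and Weidl. Lemma 1 is modelled on Prüfer's method, the exchange in §2 on cut-and-paste arguments in index theory, and the vanishing form on Hashin–Shtrikman trial fields.

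**Conventions.** We write $p=-i\nabla$, and $\|\cdot\|_1$, $\|\cdot\|_2$ for the trace and Hilbert–Schmidt norms. The numbers of negative and nonpositive eigenvalues are $n_-$ and $n_{\le}$. Constants $C$ are absolute. Fix a smooth nonincreasing $\varphi$, equal to $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$, and put $\varpi(s)=s(1-\varphi(s))$.

We use two standard facts about self-adjoint operators.

* **(F1)** If $f'$ is the Fourier transform of a measure of mass $\Lambda$, then $\|f(E)-f(E')\|_1\le\Lambda\|E-E'\|_1$ and $\|[M,f(E)]\|_1\le\Lambda\|[M,E]\|_1$.
* **(F2)** If $f$ is $\Lambda$-Lipschitz, then $|\operatorname{tr}f(E)-\operatorname{tr}f(E')|\le\Lambda\|E-E'\|_1$ and $\|f(E)-f(E')\|_2\le\Lambda\|E-E'\|_2$.

## 2. Matrix estimates

Fix a Hermitian matrix $M$, and write $\xi=z-M$ for $z\in\mathbb R$. For a Hermitian family $\mathcal A(z)$ and a matrix $E\ge0$, put
$$\Phi(\mathcal A)=\int n_-(\mathcal A(z))\,dz,\qquad E_s=e^{isM}Ee^{-isM},\qquad \omega(E)=\int_0^1\|E_s-E\|_1ds .$$
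By subadditivity in $s$,
$$\|E_s-E\|_1\le3(1+|s|)\,\omega(E).\tag{2}$$

Let $\Lambda\ge2$. In this section $x\lesssim y$ means $x\le\Lambda^Cy$, where $C$ depends only on the orders of the derivatives or moments involved.

A *$\Lambda$-profile* is a function $h(\xi)=H(\xi^2)$ such that $H'\ge1/\Lambda$, $H(1/\Lambda)\le0$, $|H^{(k)}|\lesssim1$ for $k\ge1$, and $H(s)/s$ is constant for $s\ge\Lambda$. For $t\ge0$, let $\kappa_h(t)$ be the positive root of $h=t$.

A *one-way perturbation* is a sum $X=\sum_i\epsilon_ia_i(\xi)Za_i(\xi)$ of boundedly many terms, with $Z\ge0$ and $\epsilon_i=\pm1$. Each $a_i$ is real, is supported in $[0,2]$ or in $[-2,0]$, and has all derivatives $\lesssim1$. Put
$$\nu(t)=\sum_{i,\pm}\epsilon_i\,\frac{a_i(\pm\kappa_h(t))^2}{h'(\kappa_h(t))},\qquad \mathcal E=\omega(E)+\operatorname{tr}\min(Z,Z^2).$$

**Lemma 1.** *For a $\Lambda$-profile $h$ and a one-way perturbation $X$,*
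$$\big|\Phi(h(\xi)-E+X)-2\operatorname{tr}\kappa_h(E)+\operatorname{tr}Z\nu(E)\big|\lesssim\mathcal E .$$

*Proof.* Dividing by a constant, we may assume that $h_0=h-\xi^2$ has compact support.

Call a family $T(z)=\int e^{izs}T_s\,d\mathrm m(s)$, with $\mathrm m\ge0$, *bounded* if $\int\|T_s\|\,d\mathrm m\lesssim1$, and *negligible* if $\int\|T_s\|_1d\mathrm m\lesssim\mathcal E$. Write $\equiv$ for equality modulo negligible families. Multiplication by bounded families preserves negligibility. A Hermitian negligible family satisfies
$$\pm T(z)\le Y:=\tfrac12\int(|T_s|+|T_s^*|)\,d\mathrm m,\qquad\operatorname{tr}Y\lesssim\mathcal E.\tag{3}$$

Replace $E$ by $\int_0^1E_s\,ds$ and $Z$ by $\min(Z,\Lambda^{-C_*})$, with $C_*$ large. This changes the family negligibly and the two traces by $\lesssim\mathcal E$. Now $\|[M,E]\|_1+\|Z\|_2^2\lesssim\mathcal E$. Put $K=\kappa_h(E)\ge\Lambda^{-1/2}$. By (F1), $\|[M,K^\alpha]\|_1\lesssim\mathcal E$ for $\alpha=\frac12,1,2$.

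*Step 1: a calculus.* Let $\operatorname{Op}f=\sum f(z-\alpha,\kappa)P_\alpha Q_\kappa$, where $P_\alpha$ and $Q_\kappa$ are the spectral projections of $M$ and $K$. Let $\mathcal S$ be the algebra of functions $f=\int e^{i(s\xi+s'\kappa)}d\mathrm m$ for which all moments of $|\mathrm m|$ are $\lesssim1$. For $f\in\mathcal S$ we have $\operatorname{Op}f=\int e^{is\xi}e^{is'K}d\mathrm m$. Moreover,
$$\|[e^{is\xi},e^{is'K}]\|_1\lesssim|ss'|\,\mathcal E .$$
Hence $\operatorname{Op}$ is a $*$-homomorphism on $\mathcal S$ modulo negligible families, and $\operatorname{Op}f$ commutes with $\xi$ and $K^2$ modulo such families.

*Step 2: reduction to $\xi^2-K^2$.* Let
$$r(\xi,\kappa)=\Big(\frac{\xi^2-\kappa^2}{h(\xi)-h(\kappa)}\Big)^{1/2},\qquad S=\operatorname{Op}r.$$
The functions $r-1$, $r^{-1}-1$ and $(r+1)^{-1}-\frac12$, and all their derivatives, are $\lesssim(1+\xi^2+\kappa^2)^{-1}$. So they lie in $\mathcal S$, as does
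$$f_0=(h(\xi)-h(\kappa))(r-1)=\frac{h_0(\kappa)-h_0(\xi)}{r+1}.$$
For $\mathcal H=h(\xi)-h(K)$, Step 1 gives $\mathcal H(S-1)\equiv\operatorname{Op}f_0$. Therefore
$$S^*\mathcal HS\equiv\mathcal H+\operatorname{Op}\big((r+1)f_0\big)=\xi^2-K^2.$$

Conjugation by $S$ changes $n_-$ by at most $\dim\ker S\le\|\operatorname{Op}(1/r)S-1\|_2^2$. Write $1/r-1=\int f_t(\xi)e^{it\kappa}dt$, and let $\mathrm m$ represent $r-1$. Then
$$\operatorname{Op}(1/r)S-1=\iint f_t(\xi)\,[e^{itK},e^{is\xi}]\,e^{is'K}\,dt\,d\mathrm m .$$
For a constant matrix $B$ we have $\int\|f_t(\xi)B\|_2^2dz=\|f_t\|_{L^2}^2\|B\|_2^2$ and $\|B\|_2^2\le\|B\|\|B\|_1$. Minkowski's inequality now gives $\int\dim\ker S\,dz\lesssim\mathcal E$.

*Step 3: linearisation.* For a Hermitian matrix $B$, the form $\langle u,Bu\rangle+2\operatorname{Re}\langle u,\xi w\rangle-\|w\|^2$ has negative index $n_-(\xi^2+B)+\dim$, where $\dim$ is the size of $M$. Apply this to $\xi^2+B=S^*(\mathcal H+X)S$, and substitute
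$$u=(2K)^{-1/2}(v_++v_-),\qquad w=(K/2)^{1/2}(v_+-v_-).$$
Since $K^{-1/2}\xi K^{1/2}\equiv\xi$, the resulting family is
$$\mathcal L\equiv\mathcal L_0+\sum\epsilon_iA_i^*ZA_i,\qquad\mathcal L_0=(\xi-K)\oplus(-\xi-K).$$
Here $A_i=(\operatorname{Op}f_i,\operatorname{Op}f_i)$ and $f_i=a_ir(2\kappa)^{-1/2}$. After a smooth cutoff below the spectrum of $K$, $f_i$ lies in $\mathcal S$.

Write $f_i=f_i(\pm\kappa,\kappa)+\tau_i^\pm\cdot(\pm\xi-\kappa)$. Taylor's formula shows that $\tau_i^\pm\in\mathcal S$. Thus $A_i\equiv b_i+T_i\mathcal L_0$, where
$$b_i=(f_i(K,K),f_i(-K,K)),\qquad T_i=(\operatorname{Op}\tau_i^+,\operatorname{Op}\tau_i^-).$$
Put $R=-\frac12\sum\epsilon_iT_i^*Z(A_i+b_i)$. For $C_*$ large, $\|R\|<1$. Products of bounded families with two factors $Z$ are negligible, so
$$(1+R)^*\mathcal L(1+R)\equiv\mathcal L_0+\sum\epsilon_ib_i^*Zb_i .$$
One entry of each $b_i$ vanishes. The last sum is therefore $Z_+\oplus Z_-$. Since $r(\pm\kappa,\kappa)^2=2\kappa/h'(\kappa)$, its trace is $\operatorname{tr}Z\nu(E)$.

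By (3), our family lies between two families of the form $(z-B_+)\oplus(B_--z)$, with $B_\pm=M\pm(K-Z_\pm)$ up to trace norm $\lesssim\mathcal E$. The lemma follows from the identity
$$\int\big(n_-(z-B_+)+n_-(B_--z)-\dim\big)dz=\operatorname{tr}(B_+-B_-).\qquad\square$$

**The exchange.** Let $\vartheta$ be smooth and even, equal to $\pi/2$ for $|\xi|\le\alpha$ and to $0$ for $|\xi|\ge\beta$. Put
$$\mathcal U=\begin{pmatrix}\cos\vartheta&\sin\vartheta\\-\sin\vartheta&\cos\vartheta\end{pmatrix}=1+\int\mathrm u(s)e^{is\xi}ds .$$
If two functions agree for $\alpha\le|\xi|\le\beta$, conjugating their direct sum by $\mathcal U$ exchanges their parts in $|\xi|\le\alpha$. Applying the bound in (3) to $\mathcal U^*[E\oplus E,\mathcal U]$ gives $Y\ge0$ such that
$$\mathcal U^*(E\oplus E)\mathcal U\le(E+Y)\oplus(E+Y),\qquad \operatorname{tr}Y\le C(1+\|\mathrm u\|_{L^1})\int|\mathrm u(s)|\,\|E_s-E\|_1ds.\tag{4}$$

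**Lemma 2.** *The upper bound for $\Phi$ in Lemma 1 also holds for $h=e^{\xi^2}-2\varphi(8\xi^2/\delta^2)$, $0<\delta\le\frac12$, with $\Lambda=1/\delta$.*

*Proof.* Let $o_1=h$, and $o_j=e^{\xi^2}-e^{j^2}\varpi(j^2-\xi^2)$ for $j\ge2$. Obtain $\hat o_j$ from $o_j$, and $\check o_j$ from $o_{j+1}$, by the same monotone interpolation on $j+2\le|\xi|\le j+3$ to the tail $e^{(j+3)^2}\xi^2$.

The exchange on $[j+1,j+2]$ turns $o_j\oplus\check o_j$ into $o_{j+1}\oplus\hat o_j$. For $j=1$ it moves $X$ entirely to the summand $\hat o_1$. Put $E_1=E$ and $E_{j+1}=E_j+Y_j$, with $Y_j$ from (4). Then
$$\operatorname{tr}Y_j+\omega(E_{j+1})\le(2j)^{Cj}\omega(E).$$

For $j\ge2$, both $e^{-j^2}\hat o_j$ and $e^{-j^2}\check o_j$ are $e^{Cj}$-profiles, and $\kappa_{o_j}$ is $e^{2-j^2}$-Lipschitz. The exchange gives
$$\Phi(o_j-E_j)+\Phi(\check o_j-E_j)\le\Phi(o_{j+1}-E_{j+1})+\Phi(\hat o_j-E_{j+1}),$$
and $\kappa_{o_j}+\kappa_{\check o_j}=\kappa_{o_{j+1}}+\kappa_{\hat o_j}$. So, by Lemma 1, the numbers $x_j=\Phi(o_j-E_j)-2\operatorname{tr}\kappa_{o_j}(E_j)$ satisfy
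$$x_j\le x_{j+1}+(2j)^{Cj}e^{-j^2}\omega(E).$$
Also $x_j\le2\dim\cdot\,e^{2-j^2}\|E_j\|\to0$. Hence $x_2\le C\omega(E)$. The step $j=1$, with Lemma 1 applied to $\hat o_1-E_2+X$ and to $\check o_1-E$, completes the proof. $\square$

## 3. A Weyl bound with linear error

A *potential* is a function $E$ on $\mathbb R^m$ whose values are nonnegative operators on a separable Hilbert space $\mathfrak h$, with $|E|_1:=\int\|E(x)\|_1dx<\infty$. Put
$$\omega_{j,\delta}(E)=\int_0^1|E(\cdot+se_j/\delta)-E|_1\,ds,\qquad\omega(E)=\max_j\omega_{j,1}(E).$$
The proofs of (2) and (4) apply with $p_j$ in place of $\xi$, and $Y$ is then a potential. By Cauchy–Schwarz, if $a$ is the Fourier transform of a measure of mass $\Lambda$, then
$$a(p)^*Ea(p)\le Y\quad\text{for a potential with }|Y|_1\le\Lambda^2|E|_1.\tag{5}$$

Let $h_1=e^{\xi^2}$, and for $\delta\le\frac12$ let
$$h_\delta=\varphi(\xi^2/\delta^2)e^{\xi^2}+\big(1-\varphi(\xi^2/\delta^2)\big)\,8\xi^2/\delta^2 .$$
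Put $g_\delta=h_\delta^{-1/2}$. Since $\int g_\delta^2\le2\pi\delta$, in one variable $\|g_\delta(p)Vg_\delta(p)\|_1\le\delta|V|_1$ for self-adjoint $V$.

**Lemma 3.** *Let $m=1$ and $g=g_\delta$. Suppose that $f=0$ on $[0,1]$ and $|t^kf^{(k)}(t)|\le\Lambda t^{1/2}$ for $k\le6$. Then*
$$\Big|\operatorname{tr}f(gEg)-\frac1{2\pi}\iint\operatorname{tr}f\big(g(\xi)^2E(x)\big)\,dx\,d\xi\Big|\le C\Lambda\delta\,\omega_{1,\delta}(E).$$

*Proof.* Rescale so that $g^{-2}=h:=h_\delta(\delta\,\cdot)$. The desired bound becomes $C\Lambda\omega(E)$. By (F2) we may convolve $E$ with $\frac12e^{-|x|}$. Then $E(x)\le e^{|x-y|}E(y)$, and $|E(\cdot+s)-E|_1\le C|s|\omega$, where $\omega$ is the original modulus.

Put $T=gEg$ and $f_1=f/t$, so that $\operatorname{tr}f(T)=\int\operatorname{tr}E(x)\,[gf_1(T)g](x,x)\,dx$. We use the Helffer–Sjöstrand formula
$$f_1(T)=\pi^{-1}\int\bar\partial\tilde f_1(\zeta)(T-\zeta)^{-1}d^2\zeta .$$
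The extension $\tilde f_1$ is supported in $|\zeta|\ge1$ and satisfies $|\bar\partial\tilde f_1|\le C\Lambda|\zeta|^{-3/2}\alpha^5$, where $\alpha=|\operatorname{Im}\zeta|/|\zeta|$.

Let $\Gamma=g(T-\zeta)^{-1}g$, and let $\Gamma_x=(E(x)-\zeta h(p))^{-1}$ be its frozen version, which produces the phase-space integral. The resolvent identity gives
$$(\Gamma-\Gamma_x)(x,x)=-\int\Gamma(x,y)\,(E(y)-E(x))\,\Gamma_x(y-x)\,dy .$$
Sobolev's inequality on $[x,x+1]$ gives $\|E(x)^{1/4}(gw)(x)\|^2\le C\|T^{1/2}w\|\|w\|$. Hence
$$\|E(x)^{1/4}\Gamma(x,y)\|\le C\alpha^{-1}|\zeta|^{-3/4}.$$
For $t\ge0$ we have $|t-\zeta h|\ge C^{-1}\alpha(t+|\zeta|h)$. So the first and third $\xi$-derivatives of $t^{3/4}/(t-\zeta h)$ have $L^1$ norm at most $C\alpha^{-4}|\zeta|^{-1/4}$. Consequently
$$\|\Gamma_x(s)E(x)^{3/4}\|\le C\alpha^{-4}|\zeta|^{-1/4}\min(|s|^{-1},|s|^{-3}).$$
Thus $\int|\operatorname{tr}E(x)(\Gamma-\Gamma_x)(x,x)|\,dx\le C\alpha^{-5}|\zeta|^{-1}\omega$. Integrate in $\zeta$. $\square$

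From now on $\mathcal U$ is the exchange on $[\delta/2,\delta]$, with $\vartheta$ a fixed function of $\xi/\delta$.

**Lemma 4.** *Let $m=1$ and $\delta<\delta'$, and put $f(t)=|\{h_{\delta'}<t\}|-|\{h_\delta<t\}|$. Let $E_0,E,Y,Y_0,Z$ be potentials. Let $X_0$ be a finite sum of terms $\pm a(p)Za(p)$ with real $a\in C_c^\infty$, and let $X$ be a one-way perturbation with $\Lambda=1/\delta$. Suppose that*
$$\mathcal U^*\big((X_0-E_0)\oplus(-E)\big)\mathcal U\ge(X-E-Y)\oplus(-E-Y-Y_0).\tag{6}$$
*Then*
$$\begin{aligned}n_-(h_{\delta'}(p)-E_0+X_0)\le{}&n_\le(h_\delta(p)-E-Y-Y_0)+\frac1{2\pi}\int\operatorname{tr}\big(f(E)-Z\nu(E)\big)dx\\&+\delta^{-C}\Big(\omega(E)+|Y|_1+\int\|Z\|_2^2dx\Big).\end{aligned}$$
*Here $\nu$ is computed for $h_{\delta'}^\circ$, where $h^\circ=h-2\varphi(8\xi^2/\delta^2)$.*

*Proof.* In the matrix setting, (6) gives
$$\Phi(h_{\delta'}-E_0+X_0)+\Phi(h^\circ_\delta-E)\le\Phi(h^\circ_{\delta'}-E-Y+X)+\Phi(h_\delta-E-Y-Y_0).$$
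Lemmas 1 and 2 estimate the second and third terms. Together with (F1) and (F2), this proves the matrix version of the claim, with $\operatorname{tr}\min(Z,Z^2)$ in the error.

We transfer it to the line. By compression, it suffices to treat $\dim\mathfrak h<\infty$. Let $M$ be multiplication by $k$ on $\ell^2(\frac{2\pi}\ell\mathbb Z\cap[-R,R];\mathfrak h)$, and replace each potential $V$ by the matrix $\ell^{-1}\hat V(k'-k)$. Testing (6) on the sums $\sum v_ke^{i(z-k)x}$ shows that these matrices satisfy (6).

Divide the matrix inequality by $2R$ and let $R\to\infty$. By monotone convergence under compression, each $\Phi/2R$ tends to the mean over quasimomenta $z$ of the negative index of the $\ell$-periodised form. (The matrix families are positive when $|z|-R$ is large.) By Szegő's limit theorem, the normalised traces tend to $(2\pi)^{-1}$ times the corresponding integrals over a period. The normalised trace norms are asymptotically bounded by the $L^1$ norms.

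Now let $\ell\to\infty$. The integrals converge to those over $\mathbb R$. Each of the two remaining forms is congruent to $1-B^*JB$, where $J$ is a diagonal sign matrix and $B=(V_i^{1/2}a_i(p))_i$, with $a_i$ continuous and $O(1/|\xi|)$. The operator $BB^*$ has kernel $V_i^{1/2}(x)(a_ia_j)^\vee(x-y)V_j^{1/2}(y)$. Periodisation replaces the Fourier integral $(a_ia_j)^\vee$ by a Riemann sum. So $BB^*$ converges in Hilbert–Schmidt norm, uniformly in $z$, and the nonzero eigenvalues of $B^*JB$ converge. The claim follows. $\square$

For $\vec\delta=(\delta_1,\dots,\delta_m)$ put $G_{\vec\delta}=\prod_j g_{\delta_j}(p_j)$ and $\omega_{\vec\delta}=\max_j\omega_{j,\delta_j}$. Define
$$\mathcal W_{\vec\delta}(E)=\int\operatorname{tr}\mathcal V_{\vec\delta}(E(x))\,dx,\qquad\mathcal V_{\vec\delta}(t)=(2\pi)^{-m}\Big|\Big\{\prod_jh_{\delta_j}(\xi_j)<t\Big\}\Big|.$$
The image of $d\xi$ under $\tau=\log h_\delta(\xi)$ has density at most $C\delta^{-1}\tau^{-1/2}e^\tau$. Convolve two such densities and integrate over the other variables. For any $i\ne j$ this gives
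$$\operatorname{Lip}\mathcal V_{\vec\delta}\le C(\delta_i\delta_j)^{-1}\prod_{l\ne i,j}\delta_l.\tag{7}$$

**Proposition 5.** *There are absolute constants $m\ge8$ and $\theta\le\frac12$ such that, for $\delta\in\{\theta,\theta^2,\dots\}$, $\vec\delta=(\delta,1,\dots,1)$ and every potential $E$,*
$$n_\le(1-G_{\vec\delta}EG_{\vec\delta})\le\mathcal W_{\vec\delta}(E)+C\delta\,\omega_{\vec\delta}(E).$$

*Proof.* Multiplying $E$ by a factor decreasing to $1$, it suffices to bound $\operatorname{Ex}(\vec\delta,E)=n_-(1-G_{\vec\delta}EG_{\vec\delta})-\mathcal W_{\vec\delta}(E)$.

Consider one step, which lowers the $j$th entry of a scale vector $\vec\alpha$ to $\theta^r$ and produces $\vec\beta$. By (2) and (4), the exchange in $p_j$ costs a potential $Y$ with $|Y|_1\le C_1\omega_{\vec\beta}(E)$. Apply Lemma 4, with $Z=Y_0=0$, to $E$ and $Y$ sandwiched by $\prod_{l\ne j}g_{\alpha_l}(p_l)$. Enlarging $Y$ slightly replaces $n_\le$ by $n_-$. Apply Lemma 3 in each of the other variables in turn. This converts the term containing $f$ into $\mathcal W_{\vec\alpha}(E)-\mathcal W_{\vec\beta}(E)$. If some $\alpha_i$ with $i\ne j$ is at least $\theta^r$, then (7) gives
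$$\operatorname{Ex}(\vec\alpha,E)\le\operatorname{Ex}(\vec\beta,E+Y)+m\,\theta^{-C_2r}\Big(\prod_{l\ne j}\alpha_l\Big)\omega_{\vec\beta}(E).\tag{8}$$
The constants $C_1,C_2$ do not depend on $m$ or $\theta$.

Put $C_3=1+2C_1$, and let $1/\theta\ge2C_3$ be an integer. In round $r=1,2,\dots$, lower to $\theta^r$ each entry that exceeds $\theta^r$. Measured at the scales reached at the end of round $r$, the modulus of the current potential is at most $(C_3^m/\theta)^r\omega_{\vec\delta}(E)$. The product in (8) is at most $\delta\,\theta^{(r-1)(m-2)}$.

Fix $m\ge8$ with $2^{-m}\theta^{-3-C_2}\le\frac12$. The errors in (8) then sum to at most $C\delta\,\omega_{\vec\delta}(E)$. After round $r$, the negative index is at most $\theta^{rm}$ times the norm $|\cdot|_1$ of the current potential, and this tends to $0$. $\square$

This $m$ is fixed from now on. Write $G=e^{-|p|^2/2}$ and $\psi=\prod_{j\le m}\varphi(p_j^2)$, and let $G_\perp,\psi_\perp$ omit the factor $j=1$. Let $\varsigma$ be a fixed smooth function of $p_1/\delta$ that equals $\operatorname{sgn}p_1$ for $|p_1|\ge\delta/2$. Put
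$$\mathcal W(E)=L_m\int\operatorname{tr}(\log E)_+^{m/2}dx,\qquad J_Z(f,g)=\langle f,Zp_1g\rangle+\langle p_1f,Zg\rangle .$$

**Proposition 6.** *For potentials $E,Y_*,Z$, consider the form*
$$\mathcal Q(v)=\|v\|^2-\langle Gv,(E+Y_*)Gv\rangle+2\operatorname{Re}J_Z(\varsigma w,w),\qquad w=\psi G^{-1}v .$$
*Regard $E^\sharp=G_\perp EG_\perp$ and $Z^\sharp=\psi_\perp G_\perp^{-1}ZG_\perp^{-1}\psi_\perp$ as functions of $x_1$. Let $\nu=0$ on $[0,1]$ and*
$$\nu(e^{\kappa^2})=e^{\kappa^2}\varphi(\kappa^2)^2\cos^2\vartheta(\kappa)\,\big(4-\sqrt\delta\,(\kappa+\kappa^{-1})\big)\qquad(\kappa>0).$$
*Put $\mathcal G=\frac1{2\pi}\int\operatorname{tr}Z^\sharp\nu(E^\sharp)\,dx_1$ and $\mathcal N^2=\int\|Z^\sharp\|_2^2dx_1$. Then, for $\delta$ as in Proposition 5,*
$$n_-(\mathcal Q)\le\mathcal W(E)-\mathcal G+C\sqrt\delta\,|Z|_1+\delta^{-C}\big(\omega(E)+|Y_*|_1+\mathcal N^2\big).$$

*Proof.* In the variable $\tilde v=g_1(p_1)v$, the form is as in Lemma 4, with $\delta'=1$ and
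$$X_0(\tilde v)=2\operatorname{Re}J_{Z^\sharp}(\varsigma\phi\tilde v,\phi\tilde v),\qquad\phi=\varphi(p_1^2)e^{p_1^2}.$$
Substitute $\tilde v=\cos\vartheta\,v_1+\sin\vartheta\,v_2$. Let $w_\pm$ be the parts of $\phi\cos\vartheta\,v_1$ with $\pm p_1>0$, and let $w_0=\phi\sin\vartheta\,v_2$. Since $J_{Z^\sharp}$ is Hermitian, the terms coupling $w_+$ with $w_-$ cancel exactly. Writing $\|w\|_*^2=\langle w,Z^\sharp w\rangle$, Cauchy–Schwarz gives
$$\begin{aligned}X_0\ge{}&\sum_\pm\Big(\|(1\pm p_1)w_\pm\|_*^2-\|(1\mp p_1)w_\pm\|_*^2-\sqrt\delta\,\|w_\pm\|_*^2-\sqrt\delta\,\|p_1w_\pm\|_*^2\Big)\\&-C\delta^{-1/2}\sum_{a\in\{1,\varsigma,p_1,\varsigma p_1\}}\|aw_0\|_*^2 .\end{aligned}$$
The first line is a one-way perturbation in $v_1$, with the stated $\nu$. By (5), the second line is at least $-\langle v_2,G_\perp Y_0G_\perp v_2\rangle$, where $|Y_0|_1\le C\delta^{-1/2}|Z|_1$. By (4) and (5), hypothesis (6) holds for the sandwiched potentials, with $|Y|_1\le C(\delta^{-1}\omega(E)+|Y_*|_1)$.

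Apply Lemmas 4 and 3 as before, and then Proposition 5 to $E+Y+Y_0$. By that proposition and (7) with $\{i,j\}=\{2,3\}$, the potential $Y_0$ costs at most $C\delta|Y_0|_1\le C\sqrt\delta\,|Z|_1$. $\square$

## 4. The Bessel–bathtub deficit

Write $x=(x',x'')\in\mathbb R^m\times\mathbb R^d$, where $d=n-m$, and take $\mathfrak h=L^2(\mathbb R^d)$. Let $b\ge10$ be a large constant. By scaling we may assume $\lambda=d/(2b)$. Constants $C_b,c_b>0$ depend only on $b$, and $n$ is large in terms of all other parameters. We identify symbols with Fourier multipliers. Put
$$\sigma=|\xi''|^2-\lambda,\quad\mu=|\xi|^2-\lambda,\quad k=(1+\varpi(\mu))^{1/2},\quad\gamma=e^{-\sigma/2}\varphi(\sigma),$$
$$V=|B^d_{\sqrt\lambda}|,\qquad\rho_0=(2\pi)^{-d}V,\qquad\rho=L_n\lambda^{n/2}.$$
We have
$$|\{\xi'':\sigma\le s\}|=V(1+s/\lambda)_+^{d/2}\le Ve^{bs},\tag{9}$$
with asymptotic equality as $d\to\infty$. For fixed $j$, $|B^{d+j+1}_{\sqrt\lambda}|/|B^{d+j}_{\sqrt\lambda}|\to\sqrt{\pi/b}$. In particular $c_b\le\rho/\rho_0\le C_b$.

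For $F\in L^2(\mathbb R^n)$ let $d\mathrm m_F=(2\pi)^{-n}|\hat F(q)|^2dq$ and $Q_F(K)=\int\min(1,|q|^2/K)\,d\mathrm m_F$.

**Lemma 7.** *If $b$ is large and $W$ is the indicator of a set of finite measure $|W|$, then*
$$\mathcal W(\gamma W\gamma)\le\rho|W|-c_b\rho_0Q'',\qquad Q''=\int\min(1,|q''|^2)\,d\mathrm m_W .$$

*Proof.* Fix $x'$, so that $W$ is a projection on $\mathfrak h$, with Fourier kernel $W(\xi,\eta)$. The operators $\gamma W\gamma$ and $W\gamma^2W$ have the same nonzero eigenvalues. For $\tau\ge1$ let $T=\gamma^2-\tau$, and let $P\le W$ be the positive spectral projection of $WTW$. The deficit is
$$I(\tau)=\operatorname{tr}WT_+W-\operatorname{tr}(WTW)_+=\operatorname{tr}T_+(W-P)+\operatorname{tr}T_-P\ge0 .$$
The two terms are the losses in Bessel's inequality and in the bathtub principle. With $f=(\log)_+^{m/2}$,
$$\rho|W|-\mathcal W(\gamma W\gamma)=L_m\iint f''(\tau)I(\tau)\,d\tau\,dx'.$$
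Here $|f''|\le C$, $f''\ge0$ on $[1,e^3]$, and $f''\ge b^{-C}$ on $\mathcal I=[e^{1/b},e^{2/b}]$. We shall use the identity
$$\int\|[W,a]\|_2^2dx'=(2\pi)^{-d}\int\|a(\cdot+q'')-a\|_{L^2}^2\,d\mathrm m_W .$$

*Lower bound on $\mathcal I$.* Writing $W=(W-P)+P$ gives
$$\iint|W(\xi,\eta)|^2\min(T_+(\xi),T_-(\eta))\le2I(\tau).$$
Let $a$ be $\gamma^2$ truncated to $\mathcal I$, minus $e^{1/b}$. Integration in $\tau$ gives $\int_{\mathcal I}I\ge\frac1{16}\|[W,a]\|_2^2$.

Consider the lines parallel to $q''$ on which the minimum of $\sigma$ lies in $[-4/b,-3/b]$. Their transverse measure is at least $V/C$. On each of them, $a$ is supported in an interval of length at most $2$ and has $L^2$ norm at least $b^{-C}$. Telescoping over $\lceil2/|q''|\rceil$ translations gives
$$\|a(\cdot+q'')-a\|_{L^2}^2\ge b^{-C}V\min(1,|q''|^2).$$
So $\mathcal I$ contributes at least $b^{-C}\rho_0Q''$.

*Upper bound for $\tau\ge e^3$.* Put $\Pi=1_{T>0}$. Since $\operatorname{tr}(WTW)_+\ge\operatorname{tr}WTW\Pi W$,
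$$I(\tau)\le\tfrac12\iint|W(\xi,\eta)|^2\big(\gamma^2(\xi)-\gamma^2(\eta)\big)\big(\Pi(\xi)-\Pi(\eta)\big).$$
Hence $\int_{e^3}^\infty I\le\frac12\|[W,\gamma^2]\|_2\|[W,(\gamma^2-e^3)_+]\|_2$. For $a=a(\sigma)$ supported in $\sigma\le2$, radial symmetry gives
$$\|a(\cdot+q'')-a\|_{L^2}^2\le C\min(1,|q''|^2)\int(a^2+a'^2)\,d\xi''.$$
By (9), the last integral is at most $CVe^{2b}$ for $\gamma^2$ and $CVe^{-3b}$ for $(\gamma^2-e^3)_+$. So this range contributes at least $-Ce^{-b/2}\rho_0Q''$, which is absorbed for large $b$. $\square$

**Uniform symbol estimates.** Call a symbol *tame* if it is a smooth function of $(\xi',\sigma)$, independent of $n$, which vanishes for large $\sigma$ and whose derivatives of every order are $O(e^{2|\sigma|}(1+|\xi'|)^{-j})$ for every $j$. Put
$$[a]_r=\Big(V^{-1}\int|a|^rd\eta\Big)^{1/r},\qquad\Upsilon=1+|\sigma(\eta)|+|\eta'|^2+\frac{(\eta\cdot q)^2}{|q|^2}.$$
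From $\mu(\eta+q)=\mu(\eta)+2\eta\cdot q+|q|^2$ we get
$$(C\Upsilon)^{-1}\le\frac{k(\eta+q)^2}{1+|q|^2}\le C\Upsilon.\tag{10}$$

A coordinate on a sphere of radius $O(\sqrt d)$ in $\mathbb R^d$ has bounded moments. With (9), this gives $[\Upsilon^ja]_r=O(1)$ for tame $a$ and $1\le r\le4$, uniformly in $n$ and $q$. Write $a^q=a(\cdot+q)$. By (10), and the mean value theorem when $|q|\le1$,
$$[a/k^q]_r=O\big((1+|q|)^{-1}\big),\qquad[a^q-a]_r=O(\min(1,|q|)),\qquad[k^q(a^q-a)]_r=O(|q|).\tag{11}$$
The constants depend only on $b$ and $a$. The same estimates hold with the variable $\xi_1$ omitted.

If an operator $T$ sends frequency $\eta$ to $\eta+q$ with kernel $(2\pi)^{-n}\hat F(q)z(\eta,q)$, then
$$\|T\|_2^2=(2\pi)^{-m}\rho_0\int[z(\cdot,q)]_2^2\,d\mathrm m_F .$$
Let $\|T\|_{\rm loc}^2$ be the sum of these expressions for $\partial_{\eta'}^\alpha z$, $|\alpha|\le m$. These derivatives correspond to multiplying the operator-valued kernel $T(x',y')$ by $(x'-y')^\alpha$. Cauchy–Schwarz with the weight $(1+|x'-y'|^2)^m$ therefore gives
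$$T^*T\le Y\quad\text{for a potential with }|Y|_1\le C\|T\|_{\rm loc}^2.\tag{12}$$

## 5. Regularising the domain

Let $\chi=1_\Omega$ and $R=(1-\Delta)^{-1}$.

**Lemma 8.** *Given $\varepsilon\in(0,1)$ and a function $\mathcal C:[1,\infty)\to[1,\infty)$, there is $n_*$, independent of $n$ and $\Omega$, with the following property. There exist $K\in[1,n_*]$, an indicator $W$, and bounded $y,F\in L^1$ such that, with*
$$D=\int y,\qquad D_1=\int\chi(1-W),\qquad Q=Q_W(1),$$
*the following hold:*

* *(a) $0\le y\le n_*$, $y=0$ on $\Omega$, and $\langle y,Ry\rangle\le D$;*
* *(b) $\int W(1-\chi)\le\varepsilon D$ and $Q_W(K)\le\varepsilon D$;*
* *(c) $F=1-W$ on $\Omega$, and $\mathcal C(K)\langle F,RF\rangle\le\varepsilon^2D$;*
* *(d) $\langle y,RW\rangle\ge D-Q-D_1$.*

*Proof.* Define
$$\eta_0=\tfrac12,\qquad K_i=\frac{32}{\varepsilon\eta_i^2},\qquad\eta_{i+1}=\min\Big(\frac{\eta_i}2,\frac{\varepsilon^2}{4\mathcal C(K_i)}\Big).$$
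Put $N=\lceil32/\varepsilon\rceil$ and $n_*=K_N$. Let $R_*=(1-\Delta+n_*(1-\chi))^{-1}$, $U=R_*\chi$ and $y=n_*(1-\chi)U$.

By the maximum principle, $0\le U\le R\chi\le1$. Also $Ry=R\chi-U\le1$. This gives (a) and $D=|\Omega|-\int U$. Testing the equation for $U$ against $U$ gives
$$\|\nabla U\|^2\le\int_\Omega(1-U)=D+D/n_*\le2D.$$
Thus $|\Omega\cap\{U\le\frac12\}|\le4D$. So for some $i<N$,
$$|\Omega\cap\{\eta_{i+1}<U\le\eta_i\}|\le\varepsilon D/8 .$$

Take $W=1_{U>\eta_{i+1}}$ and $K=K_i$. Then $\int W(1-\chi)\le D/(n_*\eta_N)\le\varepsilon D/8$. The function
$$W_0=\min\Big(1,\frac{(U-\eta_{i+1})_+}{\eta_i-\eta_{i+1}}\Big)$$
satisfies $\|W-W_0\|^2\le\varepsilon D/4$ and $\|\nabla W_0\|^2\le8D/\eta_i^2$. Since $Q_W(K)\le2\|W-W_0\|^2+2\|\nabla W_0\|^2/K$, this proves (b).

Let $\chi_1=\chi(1-W)$, $U_1=R_*\chi_1\le U$, and $F=(1-\Delta)U_1$. Then $F=\chi_1$ on $\Omega$, and $\langle F,RF\rangle\le\int\chi_1U_1\le4\eta_{i+1}D$. This proves (c).

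Finally, $\chi\le W+\chi_1$ and $\langle RW,1-W\rangle\le Q$. Hence
$$\langle y,RW\rangle=\langle R\chi-U,W\rangle\ge D-\langle R\chi,1-W\rangle\ge D-Q-D_1.\qquad\square$$

**Choice of directions.** This is the step that exploits the high dimension. Let $n\ge n_*$. Under a random rotation, $q_j^2$ has mean $|q|^2/n$. Moreover $Q_W(n)\le\varepsilon D$ and $\|y\|^2\le nD$. By Markov's inequality we can choose coordinates in which
$$\int\min(1,|q'|^2)\,d\mathrm m_W\le3m\varepsilon D,\qquad\int\frac{1+q_1^2}{1+|q|^2}\,d\mathrm m_y\le4D.\tag{13}$$

Let $\delta$ be the largest power of $\theta$ not exceeding $b^{-3m}$, and let $0<t<1$. Put
$$E=\gamma W\gamma,\qquad Z=t\,\beta y\beta,\qquad\beta=\varphi(b\sigma)e^{\sigma/2}.$$
A difference of two indicators has $L^1$ norm equal to its squared $L^2$ norm. So (9) and (13) give
$$\omega(E)\le C_b\rho_0\varepsilon D,\qquad Q''\ge Q-3m\varepsilon D,\qquad|Z|_1\le Ct\rho_0D.\tag{14}$$

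## 6. Comparison with the Dirichlet form

**Lemma 9.** *For a suitable function $\mathcal C$ depending only on $b$, there is a potential $Y_*$ such that the form of Proposition 6 satisfies*
$$N_\Omega(\lambda)\le n_-(\mathcal Q)+C_b\rho_0\varepsilon(D+Q),$$
$$|Y_*|_1\le\rho_0\big(b^Ce^{-b/2}tD+C_bt^2D+C_b\varepsilon(D+Q)\big).$$

*Proof.* Put $A=G\gamma$ and $S=\mu-1+A^2$. Since $A^2\ge e^{-\mu}\varphi(\mu)^2$, we have $S\ge0$ everywhere and $S\ge c_bk^2$ where $\mu\ge1/b$.

Let $u\in H_0^1(\Omega)$, extended by zero, and put $v=Au$. With $\Pi=\varphi(b\mu)$ we have $\Pi u=\Theta Gv$, where $\Theta=\Pi e^{\mu/2}G^{-1}$ is tame.

*Step 1: replacing $\chi$ by $W$.* Put $\zeta=1-W$, so that $\zeta u=Fu$. The identity $\|v\|^2=\langle Wu,WAv\rangle+\langle\zeta u,A^2u\rangle$ gives
$$\|v\|^2-\|WAv\|^2\le\langle u,(\mu-S)u\rangle-\|\zeta u\|^2+2\operatorname{Re}\langle\zeta u,A^2u\rangle.$$
Let $B=[A^2,W]$ and $P=\varphi(\mu/K)$. Then
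$$\langle\zeta u,A^2u\rangle=\langle\zeta u,(1-P)Bu\rangle+\langle PFu,Bu\rangle+\|AFu\|^2 .$$
Therefore
$$\|v\|^2-\langle Gv,EGv\rangle\le\langle u,(\mu-S)u\rangle+\sum_{i=1}^4\|T_iu\|^2,\tag{15}$$
where $T_1=(1-P)B$, $T_2=\varepsilon^{1/2}B$, $T_3=\varepsilon^{-1/2}PF$ and $T_4=\sqrt2AF$. We claim that
$$\sum_{i=1}^4\big(\|T_i\Theta\|_{\rm loc}^2+\|T_ik^{-1}\|_2^2\big)\le C_b\rho_0\varepsilon(D+Q).\tag{16}$$

The kernel of $B$ is $(2\pi)^{-n}\hat W(q)\big((A^2)^q-A^2\big)(\eta)$. So (11) and Hölder's inequality bound the contribution of $T_2$ by $C_b\rho_0\varepsilon Q$.

By (10), $|q|^2\le CK\Upsilon$ on the support of $P^q$. Hence
$$|\partial^\alpha_{\eta'}(1-P^q)|\le C\Upsilon^{|\alpha|}\min(1,k^q/\sqrt K).$$
By (11), the contribution of $T_1$ is therefore at most $C_b\rho_0Q_W(K)\le C_b\rho_0\varepsilon D$.

For tame $a,a_1$ we have
$$[a^qa_1]_2\le[ka]_4[a_1/k^q]_4=O\big((1+|q|)^{-1}\big),\tag{17}$$
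and $[a^q/k]_2$ obeys the same bound. Both $A$ and $P$ are tame. So $T_3$ and $T_4$ contribute at most $\varepsilon^{-1}\mathcal C(K)\rho_0\langle F,RF\rangle$, with $\mathcal C(K)$ depending only on $b$ and $K$. This defines $\mathcal C$, and Lemma 8(c) completes the proof of (16).

Split $u=\Theta Gv+(1-\Pi)u$ in the terms $\|T_iu\|^2$. By (12), $2\sum\|T_i\Theta Gv\|^2$ is dominated by a potential of the permitted size. Next impose one linear condition on $u$ for each singular value of $T_ik^{-1}$ above a small $c_b$. By (16), these conditions define a subspace of codimension at most $C_b\rho_0\varepsilon(D+Q)$, on which
$$2\sum\|T_i(1-\Pi)u\|^2\le\tfrac12\langle u,Su\rangle .$$

*Step 2: the vanishing form.* Put $a=\psi\,\varphi(b\sigma)$ and $f=\varsigma au=\Theta_0Gv$, where $\Theta_0=\varsigma\psi\beta G^{-2}$ is tame. The last term of $\mathcal Q(v)$ equals $2t\operatorname{Re}J_y(f,au)$.

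Both $u$ and $\nabla u$ vanish almost everywhere outside $\Omega$, so $J_y(f,u)=0$. Write $1=a+a_1+a_2$ with $a_1=(1-\psi)\Pi$. Then $a_2$ is bounded and vanishes for $\mu\le1/b$, and
$$J_y(f,au)=-J_y(f,a_1u)-J_y(f,a_2u).$$

For the term with $a_2$, put $T_5=k^{-1}(yp_1+p_1y)\Theta_0$. Then
$$2t|J_y(f,a_2u)|\le\tfrac12\langle u,Su\rangle+C_bt^2\|T_5Gv\|^2.$$
The kernel of $T_5$ is $(2\pi)^{-n}\hat y(q)(2\eta_1+q_1)\Theta_0/k^q$. By (10), $|\partial_{\eta'}^\alpha(1/k^q)|\le C\Upsilon^{|\alpha|}/k^q$. So (13) gives $\|T_5\|_{\rm loc}^2\le C_b\rho_0D$.

For the term with $a_1$, Cauchy–Schwarz gives
$$2|J_y(f,a_1u)|\le\sum_{l=0,1}\Big(e^{-b/2}\|y^{1/2}p_1^l\Theta_0Gv\|^2+e^{b/2}\|y^{1/2}p_1^l(1-\psi)\Theta Gv\|^2\Big).$$
By (9), $\|y^{1/2}p_1^l\Theta_0\|_{\rm loc}^2\le b^C\rho_0D$. The symbol $(1-\psi)\Theta$ is supported where $|\xi'|\ge1$ and $\sigma\le2/b-|\xi'|^2$. So (9) also gives
$$\|y^{1/2}p_1^l(1-\psi)\Theta\|_{\rm loc}^2\le b^C\rho_0D\int_{|\xi'|\ge1}|\xi'|^Ce^{(1-b)|\xi'|^2}d\xi'\le b^Ce^{-b}\rho_0D .$$

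Let $Y_*$ be the sum of the potentials supplied by (12) in the two steps. By (15), $\mathcal Q(Au)\le\langle u,\mu u\rangle$ on the subspace from Step 1. The right side is negative definite on the span of the eigenfunctions with eigenvalue below $\lambda$. The lemma follows. $\square$

## 7. The gain and the proof of the theorem

**Lemma 10.** *For large $b$ there is $j_0$, with $b^{-m}\rho_0\le j_0\le C_b\rho_0$, such that*
$$\mathcal N^2\le C_b\rho_0t^2D,\qquad\mathcal G\ge tj_0(D-Q-D_1)-C_b\rho_0t\sqrt{DQ}.$$

*Proof.* Work on $L^2(\mathbb R^{n-1})$, and write $q=(q_1,q_\perp)$. The symbols $A=G_\perp\gamma$ and $a=\psi_\perp\beta G_\perp^{-1}$ are tame, and $E^\sharp=AWA$, $Z^\sharp=t\,aya$. Since
$$\frac1{1+|q_\perp|^2}\le\frac{1+q_1^2}{1+|q|^2},$$
the bound on $\mathcal N$ follows from (17) and (13).

With $\zeta=1-W$ we have
$$AWA-WA^2W=[A,W]A+W[W,A^2],\qquad\nu(WA^2W)=W\nu(WA^2W+\zeta A^2\zeta).$$
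The argument of the last $\nu$ differs from $A^2$ by an operator of Hilbert–Schmidt norm $\|[W,A^2]\|_2$. So (F2) and (11) give
$$\int\|\nu(E^\sharp)-W\nu(A^2)\|_2^2\,dx_1\le C_b\rho_0Q.$$
Hence $\mathcal G\ge t\langle y,j(p)W\rangle-C_b\rho_0t\sqrt{DQ}$, where
$$j(q)=(2\pi)^{-n}\int_{\mathbb R^{n-1}}a(\eta+q_\perp)\,a(\eta)\,\nu(A(\eta)^2)\,d\eta .$$

Put $j_0=j(0)$. By (11), $|j(q)-j_0|\le C_b\rho_0|q|$ and $|j(q)|\le C_b\rho_0/(1+|q_\perp|)$. Thus
$$\Big|j(q)-\frac{j_0}{1+|q|^2}\Big|^2\le C_b\rho_0^2\min(1,|q|^2)\,\frac{1+q_1^2}{1+|q|^2}.$$
By (13) and Cauchy–Schwarz,
$$\langle y,j(p)W\rangle\ge j_0\langle y,RW\rangle-C_b\rho_0\sqrt{DQ}.$$
In view of Lemma 8(d), it remains to bound $j_0$ from below.

Let $\eta$ be uniformly distributed in $B^{n-1}_{\sqrt\lambda}$, and put $\kappa=(\lambda-|\eta|^2)^{1/2}$. Then
$$j_0=(2\pi)^{-n}|B^{n-1}_{\sqrt\lambda}|\;\mathbb E\Big[\psi_\perp(\eta)^2\varphi(\kappa^2)^2\cos^2\vartheta(\kappa)\big(4-\sqrt\delta(\kappa+\kappa^{-1})\big)\Big].$$
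As $n\to\infty$, $\kappa^2$ converges in law to an exponential variable of mean $1/b$, and $\eta_2,\dots,\eta_m$ to centred Gaussians of variance $1/(2b)$. The limit of the expectation is therefore at least
$$4\,\mathbb P(\delta\le\kappa\le1,\ |\eta_2|,\dots,|\eta_m|\le1)-\sqrt\delta\,(2+\sqrt{\pi b}),$$
which exceeds $2$ for large $b$. The prefactor, divided by $\rho_0$, tends to $(2\pi)^{-m}(\pi/b)^{(m-1)/2}$, which exceeds $b^{-m}$ for large $b$. $\square$

**Proof of the Theorem.** Combine Proposition 6, Lemmas 7, 9 and 10, and (14). Since $|W|\le|\Omega|-D_1+\varepsilon D$,
$$\begin{aligned}N_\Omega(\lambda)\le{}&\rho|\Omega|-\rho D_1-c_b\rho_0Q-tj_0(D-Q-D_1)+\big(C\sqrt\delta+b^Ce^{-b/2}\big)t\rho_0D\\&+C_b\rho_0\big(t\sqrt{DQ}+t^2D+\varepsilon(D+Q)\big).\end{aligned}$$
We choose the constants in the following order.

1. Fix $b$ so large that Lemmas 7 and 10 hold and $C\sqrt\delta+b^Ce^{-b/2}\le\frac12b^{-m}$. This is possible because $\delta\le b^{-3m}$. The last term on the first line is then at most $\frac12tj_0D$.
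2. Use $C_bt\sqrt{DQ}\le\frac14c_bQ+C_b'\,t^2D$. Fix $t$ so small that $tj_0\le\min(\frac12\rho,\frac14c_b\rho_0)$ and the terms in $t^2D$ total at most $\frac14tj_0D$.
3. Fix $\varepsilon$ with $C_b\varepsilon\le\frac18\min(c_b,tb^{-m})$.
4. Take $n_0\ge\max(n_*,2m)$ large enough for the limits used above.

None of these choices depends on $\Omega$. For $n\ge n_0$ we obtain, with an absolute $c'>0$,
$$N_\Omega(\lambda)\le\rho\big(|\Omega|-c'(D+D_1+Q)\big).$$
Finally, $n/\lambda\le4b$ and $\|W-\chi\|^2\le D_1+D$. Hence
$$\mathcal P_\Omega(n/\lambda)=\int\big(1-e^{-n|q|^2/\lambda}\big)\,d\mathrm m_\chi\le4b\,Q_\chi(1)\le8b\,(Q+D_1+D).$$
The theorem follows with $c=c'/(8b)$. $\square$
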